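\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Question}[theorem]{Question}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\Top}{Top}

\title{Unknot diagrams that need \\ linearly many extra crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A diagram of the unknot can be turned into a round circle by Reidemeister moves, but its number of crossings may have to rise on the way. We prove that it may have to rise by a definite proportion: there is $\varepsilon>0$ such that, for all large $n$, some $n$-crossing unknot diagram cannot be untangled without reaching $(1+\varepsilon)n$ crossings.

\smallskip \noindent \small 2020 Mathematics Subject Classification: 57K10, 57M15, 05C10
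\end{abstract}

\section{Introduction}

Let $D$ be a diagram of the unknot in the 2-sphere, with $\crs D$ crossings. Define $\Top D$ to be the least $T$ such that Reidemeister moves can carry $D$ to the crossingless diagram through diagrams with at most $T$ crossings. (Working in the plane can only increase it.) Kauffman \& Lambropoulou \cite{KL} call $\Top D/\crs D$ the \emph{recalcitrance} of $D$.

Examples with $\Top D>\crs D$ go back to Goeritz \cite{Goeritz}. The following is a quantitative form of problems raised in \cite{Burton, HK}.

\begin{Question}
How fast can $\Top D-\crs D$ grow with $\crs D$? In particular, must recalcitrance tend to $1$ as $\crs D\to\infty$?
\end{Question}

\noindent Dynnikov's work \cite{Dynnikov} gives a quadratic upper bound; see also \cite{HK, Lackenby}. Burton et al.\ \cite{Burton} verified by computer that three extra crossings can be needed, and explained that a claim of unbounded recalcitrance in \cite{KL} is unproved. Lunel, de~Mesmay \& Spreer \cite{LMS} record the conjecture that $\Top D-\crs D$ is unbounded, and show that splitting an $n$-crossing diagram of a split \emph{link} can take $\Omega(\sqrt n)$ extra crossings. We obtain a linear lower bound for the unknot itself.

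\begin{theorem}\label{main}
There are $\varepsilon,C>0$ such that for every sufficiently large $n$ some diagram $D$ of the unknot has $\crs D=n$ and
\begin{equation}\label{lower}
\Top D\ \geq\ (1+\varepsilon)\,n.
\end{equation}
Indeed, every sequence of Reidemeister moves from $D$ to a diagram with fewer than $n-C$ crossings includes a diagram with at least $(1+\varepsilon)n$ crossings.
\end{theorem}

There are two ideas behind (\ref{lower}). One is to treat $\Top$ as a \emph{filling length}. Measure a path in the sphere by the number of strands it crosses. An overpass may be rerouted freely, and the cost is the greatest length it attains in transit. Riley \& Thurston \cite{RT}, after Frankel \& Katz \cite{FK}, force such homotopies to be long by fattening a tree into grids. Our diagrams resemble fattened trees with sixteen branches, which we call \emph{tubes}. Each tube has depth comparable to its number of crossings. The knot is trivial only because of two \emph{flaps}, an overpass and an underpass, which encircle half of the tubes. A flap is tied to the rest of the knot, so lifting it off a tube stretches it along the whole tube, like the based loop on a cylinder in \cite{BR}. The tubes form a star, whereas the trees of \cite{RT} branch repeatedly.

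The difficulty is that the tubes are part of the knot, and the moves might make them shallow. The other idea is to make depth a consequence of topology. We build the tubes from many small pretzel tangles. Bennequin's inequality and a rank count modulo $3$ show that most of these can be seen in \emph{any} nearly minimal diagram of a tube. Menasco's theorem on Conway spheres shows that they occur in the right order, and planarity then forces the diagram to be deep (Proposition~\ref{depth}). To keep track of the tubes within an unknot, we place the ends of the arcs that form each tube deep inside other tubes. So each tube keeps its topology because the others are deep, and stays deep because it keeps its topology.

Making an unknot from a band with looped ends is due to Freedman, He \& Wang \cite{FHW}, and was proposed as a source of hard diagrams in \cite{Burton}. Tying up almost all of the crossings in a rigid part of the diagram is a strategy of \cite{LMS}.

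\section{Constructing the diagrams $D_N$}\label{construction}

Let $h$ be an odd integer, to be fixed in Section~\ref{depth section}, and let $N\geq h$ be large. Constants implicit in $O(\cdot)$ are absolute.

Draw two simple arcs in a round disc. The first, $\alpha$, enters, spirals inwards $N$ times, turns back, and spirals out alongside itself. The second, $\beta$, consists of $40$ radial \emph{legs}, numbered in the order in which the inward spiral meets them. Legs $1$ and $40$ run out to the boundary, and each leg before the last is joined to the next by a U-turn, alternately inside the innermost and outside the outermost turn of $\alpha$. The ends and the turning point of $\alpha$ lie between legs $40$ and $1$.

The arcs meet in $e:=80N$ \emph{nodes}. A node has \emph{level} $j$ when it is on the $j$-th turn, from the outside, of either spiral. Away from levels $1$ and $N$ we see a square grid on a cylinder, with neighbouring parallel lines traversed in opposite directions. Outside the disc, close up $\alpha$ by a short arc and $\beta$ by a parallel arc. Orient $\alpha$ and $\beta$ so that these closing arcs run the same way, and join the closing arcs by a rung $\Lambda$.

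Replace each node by $h$ half-twists in which the strands run the same way. Then replace each of those crossings by a \emph{column} of three half-twists in which the strands run opposite ways. Each node has become a \emph{box} of $h$ columns, and both curves are still simple. Make all $c:=3he$ crossings positive. The tangle in the disc is the \emph{tube}, and its closure is a two-component link $L$. The two spirals and legs $1$ and $40$ are the four \emph{passages} of the tube. Each begins at an end of the tube and carries $\ell$ crossings, where $\ell=c/2$ for a spiral and $\ell=c/40$ for a leg.

A positive diagram of two intersecting simple closed curves is alternating, reduced and prime, and its Seifert circles bound the faces of one checkerboard colour. So $L$ is prime and non-split \cite{Menasco}. Seifert's algorithm gives a checkerboard surface for $L$ with first Betti number $b$, say. There are at most $e+1$ Seifert circles besides the two in each column, and the Goeritz matrix vanishes modulo $3$ as crossings come in threes. Writing $M(L)$ for the double branched cover, we get
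\begin{equation}\label{betti}
\dim H_1(M(L);\mathbb F_3)\ =\ b\ \geq\ (h-1)e.
\end{equation}

Place sixteen disjoint tubes in the sphere, indexed by the vertices of the 4-dimensional cube, which we call \emph{sites}. Distances between sites are measured in the cube. Deleting one edge from an Euler circuit of the cube leaves a trail that \emph{visits} each site twice. The \emph{core} is an arc that runs through the tubes in this order, along $\alpha$ on each first visit and along $\beta$ on each second. Between visits it follows $31$ simple arcs outside the tubes, chosen independently of $h$ and $N$. Of any two of these arcs, one is to pass over the other at all their crossings. When one is attached to $\alpha$ and the other to $\beta$ in the same tube, the former goes on top. This is consistent because two edges of the cube share at most one vertex.

Replace the core by two parallel copies, its \emph{sides}. At each end of the core, join the sides by a \emph{flap}: a simple arc outside the tubes which, together with the short gap between the sides, separates the eight tubes of even parity from the eight of odd parity. The flap at the start passes over everything and the flap at the finish passes under everything. The result is $D_N$, and
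$$\crs D_N\ =\ 64c+O(1).$$
Shrinking the flaps leaves the boundary of an embedded band, so $D_N$ is an unknot.

\section{Depth estimates}\label{depth section}

A \emph{chart} is a diagram of two oriented arcs $\alpha',\beta'$ on an oriented sphere, together with a point $\omega$ off them. View the sphere as the equator of $S^3$. Extend the ends of $\alpha'$ vertically to the north pole and those of $\beta'$ to the south pole, and add the vertical arc from pole to pole through $\omega$ (compare \cite{Turaev}). The chart is \emph{faithful} if the result is isotopic, respecting labels and orientations, to $L\cup\Lambda$, possibly with local knots tied in the components of $L$.

A crossing of $\alpha'$ with $\beta'$ is \emph{mutual}. A chart is \emph{$K$-lean} when
\begin{itemize}
\item it has at most $c+K$ crossings, all but at most $K$ of them positive and mutual, and
\item the two ends of each arc can be joined by a path that crosses the chart at most $K$ times.
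\end{itemize}
The \emph{position} of a point, measured from an end $t$ of its arc, is the number of mutual crossings between it and $t$. The \emph{zone} of $t$ is the subarc of points with positions in $[\ell/4,\,2\ell/5]$. Here $\ell=c/2$ on $\alpha'$ and $\ell=c/40$ on $\beta'$.

\begin{prop}\label{depth}
There are an odd $h$ and a constant $C_1$ with the following property. Suppose a chart is faithful and $K$-lean, where $1\leq K\leq N/C_1$. Let $t$ be one of its four ends and let $t'\neq t$ be an end of $\alpha'$. Then there are at least $N/500$ pairs $(J,Z)$ such that
\begin{enumerate}
\item $J$ is a subarc lying between $t$ and its zone;
\item $Z$ is a closed curve made of a subarc of $\alpha'$ between $t'$ and its zone, and a subarc of $\beta'$ between its two zones;
\item $Z$ separates the subarc from $t$ to the start of $J$ from the subarc that runs from the finish of $J$ to the far end of the zone of $t$.
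\end{enumerate}
The subarcs making up different pairs do not overlap.
\end{prop}

We will use two known results.

\begin{prop}[Bennequin \cite{Bennequin}, with Yamada \cite{Yamada}]\label{bennequin}
If an oriented link has a diagram with writhe $w$ and $s$ Seifert circles, then $w-s\leq-\chi(F)$ for each of its Seifert surfaces $F$.
\end{prop}

\begin{prop}[Menasco \cite{Menasco}; see also \cite{Thistlethwaite}]\label{menasco}
Suppose a link has a connected, reduced, prime alternating diagram in which every crossing is a corner of a bigon. Take finitely many disjoint spheres, each meeting the link transversely in four points and incompressible in its complement. After an isotopy of $S^3$ preserving the link, each of them misses the crossings and meets the projection sphere in one circle.
\end{prop}

To extract this from \cite{Menasco}, put the union of the spheres in standard position. Each is then either as stated or \emph{hidden}, in which case it has saddles at two crossings and each of its arcs in a face joins a saddle to a puncture. In standard position no arc joins a saddle to an edge incident with the same crossing. So a hidden sphere cannot have a saddle at a corner of a bigon.

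\medskip

Fix a faithful $K$-lean chart with $1\leq K\leq N$. We may take the paths joining its ends to visit each face at most once, and so to be simple and to cross each other $O(K)$ times. Close $\alpha'$ by an overpass and $\beta'$ by an underpass along them. This gives a connected diagram $E$ of $L$ with local knots. Call the positive mutual crossings of the chart \emph{regular}. Only $O(K)$ crossings of $E$ are not regular. Let $P$ be the tangle formed by two adjacent columns of a box.

\begin{lemma}\label{visible}
There are at least $he/2-O(e)$ disjoint discs in each of which $E$ is a copy of $P$ with regular crossings.
\end{lemma}

\begin{proof}
Let $F$ be the surface that Seifert's algorithm gives for $E$. Let $b'$ be its first Betti number and $\theta$ its symmetrised Seifert form. The components of $L$ are unknots and $E$ has $O(K)$ self-crossings, so the local knots have total genus $O(K)$. The writhe of $E$ is $\crs E-O(K)$, so Proposition~\ref{bennequin} gives $b'\leq b+O(K)$. Since $\theta$ presents the homology of the double branched cover, its nullity modulo $3$ is at least $b$ by (\ref{betti}). Hence $b'\geq b$, and $\theta$ has rank $O(K)$ modulo $3$.

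Call a corner at a crossing \emph{sharp} if it lies between two incoming or two outgoing edges. Let $\Gamma$ be the plane graph whose vertices are the faces with a sharp corner, with an edge through each crossing joining its sharp corners. These corners cut the boundary of a face into an even number of \emph{flanks}, each following a Seifert circle. The components of $\Gamma$ correspond to those complementary regions of the Seifert circles that contain crossings. If there are $r$ of them, then $\Gamma$ has $b'+r$ vertices by Euler's formula, and fewer than $r$ Seifert circles have crossings on both sides.

The boundary of a face $f$ gives a cycle $\gamma_f$ on $F$. Now $F$ is a Murasugi sum of checkerboard surfaces, one for each component of $\Gamma$. So within a component the matrix $\theta(\gamma_f,\gamma_g)$ is the Goeritz matrix \cite{GL}: up to sign, the Laplacian of $\Gamma$ with edges weighted by crossing signs. For $f$ and $g$ in different components, $\theta(\gamma_f,\gamma_g)$ is up to sign the intersection number of the cycles on $F$, and this vanishes unless $f$ and $g$ share an edge of $E$.

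It follows that joining distinct $f$ and $g$ whenever $\theta(\gamma_f,\gamma_g)\not\equiv0\pmod 3$ gives a planar graph. Take a maximal matching in it. Contracting the matched edges and five-colouring shows that at least a fifth of them form an induced matching. That gives a block-diagonal submatrix with non-zero blocks, so the matching has size $O(K)$. The unmatched vertices span a diagonal submatrix modulo $3$, which has $O(K)$ non-zero entries. So there is a set $S$ of $O(K)$ vertices such that
\begin{equation}\label{vanish}
\theta(\gamma_f,\gamma_g)\equiv0\pmod 3\qquad\text{for all }f,g\notin S.
\end{equation}
Add to $S$ the faces with a sharp corner at a crossing that is not regular. These include all vertices with loops, since a nugatory crossing is a self-crossing.

By (\ref{vanish}) the degree of each vertex outside $S$ is a positive multiple of $6$. Call such a vertex \emph{plain} if its degree is $6$. The degrees in $\Gamma$ sum to at most $6he+O(K)$, and there are $b'+r\geq(h-1)e+r$ vertices. Therefore $r=O(e)$, there are $he-O(e)$ plain vertices, and the others have total degree $O(e)$. We now discard $O(e)$ plain vertices, in three rounds.

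First discard those within distance $2$ of a vertex that is not plain, and those in components with two vertices. By (\ref{vanish}), a surviving $f$ has two neighbours, each joined to it by three edges, and the same is true of those neighbours. Let $g$ be one of them. The three edges from $f$ to $g$ cut the sphere into three lunes. All degrees are even, so these edges do not form a cut, and some path avoiding them joins $f$ to $g$. It passes through the other neighbour of $f$ and the other neighbour of $g$. So the rest of the component lies in one lune. Each of the other two lunes holds a Seifert circle with exactly two crossings on the side facing $f$.

Next discard $f$ if one of its four circles of this kind has crossings on both sides. That removes $O(r)$ vertices. Each survivor lies between two columns. Four of its flanks are edges of bigons, and we call the other two \emph{long}. The long flanks lie on different Seifert circles, since a column joins them by a path of length three in the bipartite Seifert graph.

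Finally discard $f$ if one of its long flanks contains a crossing from the other side of its Seifert circle. At most $2r$ flanks contain all such crossings on their circle. In any other case, some face $g$ on the other side has a flank with exactly one end in the flank of $f$. If $g$ survived the first two rounds, then $\gamma_f$ and $\gamma_g$ meet only in this Seifert disc, as two chords with interleaved ends. Then $\theta(\gamma_f,\gamma_g)=\pm1$, contrary to (\ref{vanish}). All other faces $g$ have $O(e)$ flanks between them, and each flank accounts for at most two faces $f$.

What remain are $he-O(e)$ hexagonal faces, each at the centre of a copy of $P$. Non-adjacent ones give disjoint copies. Ignoring multiple edges, they span paths and at most $r$ cycles in $\Gamma$, so we can take alternate ones.
\end{proof}

In the next lemma, regard the rung $\Lambda$ as one more node, of level $0$, through which both closing arcs pass.

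\begin{lemma}\label{placement}
One can choose a mutual crossing $x_\nu$ for all but $O(e/h)$ of the nodes $\nu$ of positive level so that the following hold.
\begin{enumerate}
\item The $x_\nu$ occur along $\alpha'$ and $\beta'$ in the same orders as their nodes do along $\alpha$ and $\beta$. From any end, the position of $x_\nu$ is within $O(e)$ of the position of the box of $\nu$ in the tube.
\item Smooth $E$ at all the $x_\nu$, respecting orientations. By the first part, the resulting \emph{circuits} correspond to those obtained by smoothing $\alpha\cup\beta$ at the chosen nodes. Two circuits with no node in common have linking number zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the discs of Lemma~\ref{visible}, omit the $O(K)$ that meet a closing path or contain $\omega$, and thicken the rest to balls $B_1,\ldots,B_m$. Faithfulness carries these to balls meeting $L$, with local knots, in copies of $P$, and missing $\Lambda$.

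In a small ball $B_0$ around $\Lambda$ insert a box of two columns, each of $M$ positive half-twists. Take $M$ odd and so large that this tangle is not homeomorphic to any tangle with at most $c$ crossings. The insertion turns $L$ into a link $L^+$, again drawn as two simple curves with positive crossings. Our link is now $L^+$ with local knots. Untie all local knots that lie outside the balls. Neither operation changes the order of the balls along the components, or the linking number of two circuits that do not both pass through $B_0$.

Each punctured sphere $\partial B_i$ is incompressible from the inside, because the double branched cover of $B_i$ is a Seifert space over the disc with two cone points. If it compressed to the outside, then $L^+$ would be a prime factor of the union of $B_i$ with a rational tangle. Then $H_1(M(L^+);\mathbb F_3)$ would have dimension at most $2$, whereas the Goeritz matrix shows it has dimension $b-O(1)$.

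The usual cut-and-paste argument \cite{Lickorish} shows that no local knot remains. Indeed, choose a twice-punctured sphere bounding a knotted arc and meeting $\bigcup\partial B_i$ in as few circles as possible. By incompressibility each circle separates its two punctures, and so cuts off one puncture from some $\partial B_i$. Surgery along an innermost once-punctured disc would give two spheres with fewer circles, one still bounding a knotted arc. So there are no circles. The knotted arc cannot lie in a $B_i$, whose strings are unknotted, and its ball cannot contain a $B_i$, which meets both components. So it lies outside the balls, a contradiction. By unique factorisation \cite{Hashizume}, our link is $L^+$.

By Proposition~\ref{menasco} the balls now correspond to disjoint discs in the standard diagram of $L^+$, each meeting $\alpha$ in one arc and $\beta$ in one arc. At most $e+1$ discs contain crossings of two boxes, as each of these contains a whole arc of $\alpha$ between consecutive boxes. The crossings in any other disc lie in one box and are consecutive along both curves. They do not lie in one column, as the tangle is not rational. The curves meet the columns of a box in the same order, and the crossings of a column in opposite orders. So such a disc contains at least two whole columns.

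By the choice of $M$, the disc of $B_0$ contains a crossing of the box of level $0$. So the other balls occur in the same orders from the ends of the chart as their discs do from that box. Moreover $he/2-O(e)$ discs each contain two or more columns of just one box of positive level. A box holds at most $h/2$ of these, so all but $O(e/h)$ boxes hold one. For each such box pick one, and let $x_\nu$ be a crossing of $E$ in the corresponding ball.

These $he/2-O(e)$ discs contain at least six crossings each, both in $E$ and in the tube. That accounts for all but $O(e)$ crossings of either, which gives the estimate on positions. The smoothings take place inside the balls, so circuits with no common node are carried to curves with disjoint projections.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{depth}]
Recall that $e=80N$ and $\ell\geq6hN$. Fix $h$ so large that at most $N/1000$ nodes have no $x_\nu$, and that on each passage the $x_\nu$ of level $j$ have positions within $\ell/100$ of $j\ell/N$. On each passage, then, those of level at most $N/5$ come before the zone, and some $x_\nu$ comes after it.

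The $x_\nu$ cut the two components of $E$ into \emph{pieces}. Circuits with linking number zero have equally many positive and negative crossings with each other. So there are only $O(K)$ crossings in all between circuits with no common node. Call these crossings \emph{stray}.

Choose $\lfloor N/205\rfloor$ disjoint ranges of $41$ consecutive levels in $[1,N/5]$. Discard a range if one of its nodes has no $x_\nu$, or if a piece within it has a stray crossing. For $C_1$ large, at least $N/500$ ranges remain. Take one, with middle level $j$. The pieces within $15$ levels of $j$ correspond to edges of the grid. Their circuits, and the circuits sharing a node with those, correspond to squares of the grid. Thus each such piece is disjoint from every piece at grid distance more than $4$ from it.

Follow the spiral belonging to $t'$ from its node of level $j$ on leg $2$ to its node of level $j+1$ on leg $2$, and return along that leg. Let $Z$ be the corresponding closed curve in the chart. Let $G_+$ be the union of the pieces whose nodes all have level at least $j+10$, and $G_-$ that of the pieces whose nodes all have level at most $j-10$. Both miss $Z$. Both are connected, as each consists of one arc of the first component with arcs of the second attached.

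Suppose a path joins $G_+$ to $G_-$ in the complement of $Z$. Let $p_1,\ldots,p_4$ be the crossings $x_\nu$ on $Z$ at legs $5$, $15$, $25$ and $35$. Follow the legs from $p_1$ and $p_3$ to level $j+10$, and continue the first path along a spiral to meet the second at $q_+\in G_+$. Likewise join $p_2$ and $p_4$ to a point $q_-\in G_-$ at level $j-10$. Join $q_+$ to $q_-$ in the complement of $Z$. With the four arcs of $Z$, this is a drawing of $K_{3,3}$ with parts $\{p_1,p_3,q_-\}$ and $\{p_2,p_4,q_+\}$.

The only edges independent of $q_+q_-$ are the arcs of $Z$, which it misses. Any other two independent edges are at grid distance more than $4$, and so are disjoint. This contradicts the Hanani--Tutte theorem \cite{Tutte}, by which two independent edges meet in every drawing of $K_{3,3}$. So $Z$ separates $G_+$ from $G_-$. Take $J$ to be the part of the passage from $t$ that lies between $G_-$ and $G_+$.
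\end{proof}

\section{Crossing estimates}

In each tube of $D_N$, on each side, put a \emph{mark} one third of the way along each passage. The $128$ marks cut the knot into \emph{arcs}. Those inside a tube are \emph{middles} and the others are \emph{leads}. The two leads containing flaps are \emph{caps}. The sites of an arc are those of the tubes holding its two marks. Each cap has just one site. These two sites are the ends of the deleted edge, so they have opposite parity and no lead joins them.

A \emph{window} is a middle together with its two adjacent leads, oriented so that the middle follows the core. Each visit has two windows, one for each side, and we call them \emph{twins}. Twins share a lead only when it is a cap.

A \emph{marking} of any knot diagram consists of $128$ points on it, away from the crossings, labelled in the same cyclic order as in $D_N$, together with the choices of lifts described next. All the terms above carry over.

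For each site $Y$ fix one mark at the antipode of $Y$ and one at a neighbour of that antipode. Let $\Sigma_Y$ be the double cover of the sphere branched over these two marks. It is again a sphere. Each window at $Y$ has two lifts to $\Sigma_Y$, and we designate one \emph{front} and the other \emph{back}. The front lifts of an $\alpha$-window and a $\beta$-window at $Y$ form a chart, with the first branch point as $\omega$. So each site has four charts. The two whose windows are on the same side are \emph{pure}.

The marking is \emph{valid} when the following hold, where $c_0$ is a suitable absolute constant.
\begin{enumerate}
\item[(V1)] Suppose a stretch of the knot runs from the middle of a window at $Y$, through one cap, to the middle of its twin, using only sites within distance $1$ of $Y$. Then its lift to $\Sigma_Y$ that starts in the front finishes in the back.
\item[(V2)] In each chart the signs of the mutual crossings sum to at least $c-c_0$.
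\item[(V3)] Each pure chart is faithful.
\item[(V4)] In the pure chart for its own site and side, each mark lies in the zone of the end to which its lead runs.
\end{enumerate}

In $D_N$, choose one lift of the tube at $Y$ and let the front lifts be those whose middles lie in it. Then (V1) holds because each flap separates the two branch points. For large $N$, (V2) and (V4) hold because $O(1)$ crossings lie outside the tubes. For (V3), note that outside its tube a pure chart consists of four simple tails. Of any two, one is always above the other, and those of $\alpha'$ are above those of $\beta'$. So the tails, with their vertical extensions, can be made monotone in height. With the arc through $\omega$ they form a braid converging to each pole, and these braids can be straightened. The result is $L\cup\Lambda$. Thus $D_N$ has a valid marking.

\medskip

Now let $D$ be any validly marked diagram with at most $\crs D_N+k$ crossings, where $k\geq1$. No crossing of $D$ lifts to a mutual crossing in two charts. Indeed, its two arcs determine the site, and they determine the windows unless one arc is a cap. In that case the twin windows use different lifts of the cap, by (V1).

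Using (V2), choose $c-c_0$ positive mutual crossings in each of the $64$ charts. Call their images in $D$ \emph{counted} and the other crossings of $D$ \emph{spare}. Then
\begin{equation}\label{floor}
\crs D\ \geq\ 64(c-c_0)\ =\ \crs D_N-O(1),
\end{equation}
and there are $O(k)$ spare crossings. We will repeatedly use the following observation.
\begin{itemize}
\item[$(*)$] Two arcs have a counted crossing only if they belong to windows of the two different visits to some site $Y$. If neither is a cap, then no counted crossing lifts in $\Sigma_Y$ to a crossing of the front lift of one with the back lift of the other.
\end{itemize}

By (V4), the leads of a pure chart carry at most $2c/5+c/50$ of its mutual crossings. So its two middles cross each other. Let $R_Y$ be the union of the arcs whose sites are all at distance at least $2$ from $Y$. These sites span a subgraph of the cube that stays connected when any edge is deleted, and the two sides cross at the antipode of $Y$ by (V2). So $R_Y$ is connected. It contains the branch points of $\Sigma_Y$, so its preimage $\widetilde R_Y\subseteq\Sigma_Y$ is connected too.

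\begin{lemma}\label{lean}
Every pure chart of $D$ is $O(k)$-lean.
\end{lemma}

\begin{proof}
Apart from the $c-c_0$ chosen ones, the crossings of a pure chart at $Y$ project to spare crossings. It remains to join its ends.

From an end, continue along the lifted knot until it reaches an arc of $\widetilde R_Y$. This route uses two kinds of arc. Those of the first kind do not have site $Y$, but have a neighbouring site $Y'$. They belong to the same visit to $Y'$ as does the only arc of the chart with site $Y'$. Those of the second kind are met after passing a cap, which happens at most once. They are arcs of the twin window, and are back lifts by (V1). When they occur, the other visit to $Y$ has no cap.

By $(*)$, neither kind has a counted crossing with the chart, and nor does $\widetilde R_Y$. As $\widetilde R_Y$ is connected, any two ends are joined by a path crossing the chart $O(k)$ times.
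\end{proof}

\begin{lemma}\label{slide}
There is a constant $C_2$ such that, when $k\leq N/C_2$, sliding any mark within its zone gives another valid marking. It does not change the positions of the other marks.
\end{lemma}

\begin{proof}
Let $\mu$ be the mark, $Y$ its site, and $f$ its lead. Let $t$ be the end of its pure chart to which $f$ runs. Choose a lead $f'\neq f$ of the $\alpha$-window of that chart, running to an end $t'$. If $f$ is in the $\beta$-window, choose $f'$ not to be a cap.

For $C_2$ large, Lemma~\ref{lean} and Proposition~\ref{depth} give a pair $(J,Z)$ passing through no lift of a spare crossing. By (V4), $Z$ lies on the front lifts of $f'$ and of the middle of the $\beta$-window. Let $y$ be the finish of $J$, and let $I$ be the subarc from $y$ to the far end of the zone. Then $I$ meets the subarc from $t$ to $y$ only at $y$. This is because $Z$ separates $I$ from the part before $J$, and a crossing of $I$ with $J$ would be spare.

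\emph{Suppose $f$ is not a cap}, and let $Y'$ be its other site. Then $\mu$ is an end of two charts, both at $Y'$. Let $X$ be the union of $R_Y$ and the arcs that have site $Y'$ but not site $Y$. It is connected, since on each side the middles at $Y'$ cross and a lead joins one of them to $R_Y$. The preimage of $X$ in $\Sigma_Y$, together with the back lift of $f$, is therefore a connected set containing $t$. By $(*)$ and the choice of $f'$ it misses $Z$, and so it misses $I$.

Down in the original sphere, let $X'$ be the union of $X$ and the part of $f$ from $t$ to $y$. We have shown that $I$ meets the connected set $X'$ only at $y$. So $I$ lies in a disc that meets $X'$ only at the boundary point $y$. The branch points of $\Sigma_{Y'}$ are in $R_Y$, so this disc lifts to $\Sigma_{Y'}$.

Thus, in each of the two charts, sliding $\mu$ alters only a terminal subarc, inside a disc that misses $\omega$ and the rest of the chart. No mutual crossing is gained or lost. The vertical ball over the disc contains a single arc from $y$ to a pole, so the closed-up chart changes only by a local knot. Hence it remains faithful if it was before.

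\emph{Suppose $f$ is a cap.} Then $\mu$ is an end of the two charts at $Y$ that contain the twin of its window. Apply the covering involution to them. By (V1) they now consist of our lift of $f$ and of back lifts of arcs that are not caps. Take the union of these back lifts, their continuations along the knot through neighbouring sites to $\widetilde R_Y$, and $\widetilde R_Y$ itself. This connected set contains $t$ and $\omega$. By $(*)$, as in Lemma~\ref{lean}, it misses $Z$ and hence $I$. We find a disc around $I$ as before, this time in $\Sigma_Y$, and reach the same conclusion.

Lastly, $\mu$ may be a branch point of $\Sigma_W$ for some sites $W$. Such a $W$ is at distance at least $3$ from $Y$, so its windows and its stretches in (V1) lie in $R_Y$. In both cases above the image of $I$ misses $R_Y$. So the slide changes the charts at $W$ only by an isotopy, along which we carry the front lifts. Conditions (V1)--(V4) and the positions of the other marks are therefore preserved.
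\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $k=\lfloor N/C_2\rfloor$. Consider a sequence of Reidemeister moves from $D_N$ through diagrams with at most $\crs D_N+k$ crossings. We show by induction that each diagram has a valid marking.

A move takes place in a disc, in which each strand passes through at most two crossings. Use Lemma~\ref{slide} to slide the marks, one at a time, to points outside this disc with positions within $3$ of $\ell/3$. Then make the move. The disc contains no branch point and no end of a chart, so each chart changes by Reidemeister moves away from its ends and $\omega$. This preserves (V1)--(V3). Positions change by $O(1)$, so (V4) persists.

By (\ref{floor}), every diagram in the sequence has at least $\crs D_N-O(1)$ crossings. Now $h$ is fixed and $\crs D_N=15360\,hN+O(1)$, so $k$ is at least a fixed positive multiple of $\crs D_N$. Given a large $n$, take the greatest $N$ with $\crs D_N\leq n$, and obtain $D$ by adding a bounded number of curls to $D_N$. Any sequence of moves from $D$ extends to one from $D_N$, and the theorem follows.
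\end{proof}

\section{Two concluding remarks}

The second assertion of Theorem~\ref{main} holds for every link type, with $C$ depending on the link. Form the connected sum of $D_N$ with a fixed diagram of the link, at a point outside the tubes. This adds a bounded number of spare crossings and changes the charts only by a local knot, so the proof is unaffected.

Our $\varepsilon$ is very small, and we have not shown that recalcitrance is unbounded. The argument needs almost every crossing to be counted, and says nothing about diagrams with, say, twice as many crossings as $D_N$. The largest possible value of $\Top D-\crs D$ for $n$-crossing unknot diagrams lies between constant multiples of $n$ and $n^2$, and we do not know whether it is superlinear.

\end{document}
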